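\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\Br}{{\rm Br}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Torsion over large algebraic fields]{On torsion in \'etale cohomology\\ over large algebraic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a finitely generated field $K$, and choose $e$ elements of the absolute Galois group of $K$ at random. We study the classes fixed by these elements in $H^i(X_{\bar K},\Q/\Z(j))$, away from the characteristic. When $i\neq 2j$ and the $i$-th Betti number is non-zero, we show that almost surely there are infinitely many if $e=1$, and finitely many if $e\geq 2$. Thus the behaviour conjectured by Geyer and Jarden for abelian varieties holds in all degrees and in all characteristics.

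When $i=2j$ the answer is different. We determine exactly what happens for $e=1$. We show that, apart from composition factors with bounded Galois image, three elements almost surely fix no class of large prime order, whereas two elements may. As applications we obtain results on torsion cycles of codimension two and on Brauer groups of K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}
A property of $e$-tuples of elements of a profinite group is said to hold for {\em almost all} tuples if it fails only on a set of Haar measure zero. In this article the group is an absolute Galois group, and the properties concern the torsion cohomology classes which a tuple leaves fixed.

Let $K$ be a field finitely generated over its prime field, of characteristic $p\geq 0$. Let $\bar K$ be an algebraic closure and $G_K={\rm Aut}(\bar K/K)$. The letter $\ell$ always denotes a prime different from $p$. For $\sigma=(\sigma_1,\dots,\sigma_e)\in G_K^e$ and a $G_K$-module $M$, write $M^\sigma$ for the subgroup fixed by every $\sigma_a$. For a torsion module $M=\bigoplus_\ell M_\ell$, consider the following assertions about almost all $\sigma\in G_K^e$:
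\begin{itemize}
\item[(a)] if $e=1$, then $M_\ell^\sigma\neq 0$ for infinitely many $\ell$;
\item[(b)] if $e\geq 2$, then $M_\ell^\sigma\neq 0$ for only finitely many $\ell$;
\item[(c)] for any $e\geq 1$, all the groups $M_\ell^\sigma$ are finite.
\end{itemize}

Jarden \cite{Ja} treated the module of roots of unity. Geyer and Jarden \cite{GJ} proved (a), (b) and (c) for the torsion of an elliptic curve, and conjectured them for every non-zero abelian variety. Jacobson and Jarden proved the conjecture over finite fields \cite{JJ1}, and later obtained (c) in general and (b) when $p=0$ \cite{JJ2}. Assertion (a) was proved by Zywina \cite{Zy} over number fields, and by Jarden and Petersen \cite{JP} whenever $p=0$. The proofs in characteristic zero depend on Serre's theorems on the Galois action on torsion points. These papers do not give (a) or (b) for general abelian varieties over infinite fields of positive characteristic.

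The torsion of an abelian variety is a cohomology group of degree one. Over the maximal cyclotomic extension of a number field, R\"ossler and Szamuely \cite{RS} extended Ribet's finiteness theorem from abelian varieties to all cohomology of odd degree. We consider the corresponding question for the conjecture of Geyer and Jarden: do (a), (b) and (c) hold for the cohomology of an arbitrary smooth projective variety, in any degree and with any Tate twist? The following examples show that some care is needed, even in the absence of algebraic classes.

\begin{example}\label{ex:two}
Let $E$ be the curve $y^2=x^3-x$ over $\Q$, and $M=\Br((E\times E)_{\bar\Q})$. For odd $\ell$, the module $M[\ell]={\rm End}(E[\ell])/(\Z[i]/\ell)$ can be identified with the space of $\Z[i]$-antilinear endomorphisms of $E[\ell]$, on which $G_\Q$ acts by conjugation. A linear automorphism $g$ of $E[\ell]$ acts by multiplication by $g/\bar g$. It has a non-zero fixed vector only if $g\in\F_\ell^*$, and then it acts trivially. An antilinear automorphism $g$ acts as a reflection, with fixed line $\F_\ell\, g$.

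By the theory of complex multiplication, $G_{\Q(i)}$ has open image in $\prod_\ell(\Z[i]/\ell)^*$. Take $e=2$ and $\ell$ large. If $\sigma_1$ and $\sigma_2$ both fix $i$, then $M[\ell]^\sigma\neq0$ with probability $(\ell\pm1)^{-2}$. In each of the other three cases the probability is $(\ell\pm1)^{-1}$, and these events are independent as $\ell$ varies. By the Borel--Cantelli lemmas, (b) fails on a set of measure exactly $3/4$.
\end{example}

\begin{example}\label{ex:one}
Tensor the above module with $\Z^2$, on which a generator of ${\rm Gal}(\Q(\zeta_5)/\Q)$ acts by a rotation of order four. If $\sigma\in G_\Q$ moves $i$ and generates ${\rm Gal}(\Q(\zeta_5)/\Q)$, its characteristic polynomial is $(t^2+1)^2$. So (a) fails on a set of measure $1/4$. This is a variant of an example of Serre recorded in \cite{PR}.
\end{example}

\subsection{Theorems}
By a {\em system of weight $w$} we mean a family $(T_\ell)$ of free $\Z_\ell$-modules of the same rank $n\geq1$, with continuous actions of $G_K$, satisfying the following hypotheses:
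\begin{description}
\item[H1] There are a smooth projective $K$-scheme $X$ and integers $i,j$ with $w=i-2j$, such that each $V_\ell=T_\ell\otimes\Q_\ell$ is a subquotient of $H^i(X_{\bar K},\Q_\ell(j))$.
\item[H2] There is a normal integral scheme $S$ of finite type over $\Z$, with function field $K$, over which $X$ has good reduction, and such that at each closed point of $S$ the characteristic polynomial of Frobenius on $V_\ell$ lies in $\Q[t]$ and is the same for all $\ell$ other than the residue characteristic.
\end{description}
Put $M_\ell=V_\ell/T_\ell$ and $M=\bigoplus_\ell M_\ell$. By Deligne's theorem \cite{De}, the groups $H^i(X_{\bar K},\Z_\ell(j))$ modulo torsion form a system when they are non-zero. So do the Tate modules of $\Br(X_{\bar K})$, which have weight zero. The Tate modules of an abelian variety form a system of weight $-1$.

Both examples above have weight zero. Our first theorem says that there are no exceptions in any other weight.

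\begin{theorem}\label{thm:main}
Let $K$ be a finitely generated field of any characteristic. Then assertions {\rm (a)}, {\rm (b)} and {\rm (c)} hold for every system of non-zero weight. In particular, for almost all $\sigma\in G_K^e$, the group $M^\sigma$ is infinite if $e=1$ and finite if $e\geq2$.
\end{theorem}

We now allow any weight. Fix a prime $\ell_0\neq p$, and let $\mathcal G$ be the Zariski closure of the image of $G_K$ in $GL(V_{\ell_0})$. Call a connected component of $\mathcal G$ {\em degenerate} if all its elements have the same characteristic polynomial.

\begin{theorem}\label{thm:one}
Consider a system of any weight, and let $\Omega\subset G_K$ be the inverse image of a connected component of $\mathcal G$.
\begin{enumerate}
\item If the component is not degenerate, then for almost all $\sigma\in\Omega$ we have $M_\ell^\sigma\neq0$ for infinitely many $\ell$.
\item Suppose it is degenerate, with characteristic polynomial $P$, and let $\sigma\in\Omega$. Then $M_\ell^\sigma\neq 0$ for all $\ell$ if $P(1)=0$, and for only finitely many $\ell$ otherwise.
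\item No component is degenerate if $w\neq0$, or if the identity component of $\mathcal G$ is not solvable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:several}
Consider a system of weight $w$. Let $e\geq 2$, and assume $e\geq3$ if $w=p=0$. There is a constant $C$ with the following property. For almost all $\sigma\in G_K^e$, and for all but finitely many $\ell$, the group $G_K$ acts through a quotient of order at most $C$ on every composition factor $W$ of $M[\ell]$ with $W^\sigma\neq0$.
\end{theorem}

\begin{remark}
Example \ref{ex:two} shows that the condition $e\geq3$ is needed. We do not classify the exceptions with $e=2$ and $w=p=0$. Nor do we determine the composition factors with bounded image in weight zero; that is a form of the Tate conjecture modulo $\ell$.
\end{remark}

\subsection{Applications}
\begin{corollary}\label{cor:chow}
Let $X$ be a smooth projective variety over $K$, and let $e\geq2$. For almost all $\sigma\in G_K^e$, the groups
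\[
\bigoplus_\ell H^i(X_{\bar K},\Q_\ell/\Z_\ell(j))^\sigma\quad (i\neq 2j)
\qquad\text{and}\qquad
\bigoplus_\ell CH^2(X_{\bar K})[\ell^\infty]^\sigma
\]
are finite.
\end{corollary}

For a K3 surface $X$ over a number field, Skorobogatov and Zarhin \cite{SZ} proved that $\Br(X_{\bar K})^{G_K}$ is finite. For random tuples we obtain the following.

\begin{corollary}\label{cor:k3}
Let $X$ be a K3 surface over a number field $K$. For almost all $\sigma\in G_K^e$, the set of primes $\ell$ with $\Br(X_{\bar K})[\ell]^\sigma\neq0$ is infinite if $e=1$, and finite if $e\geq3$.
\end{corollary}

\subsection{Outline of the proof}
For a general system the image of $G_K$ modulo $\ell$ is poorly understood. In positive characteristic, moreover, the images for different $\ell$ are not independent. We therefore prove two estimates for arbitrary completely reducible subgroups of $GL_n(\F_\ell)$, and use Frobenius elements to verify their hypotheses.

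Proposition \ref{prop:lower} gives a lower bound of order $1/\ell$ for the proportion of a coset having the eigenvalue $1$. As in \cite{Zy}, we apply it by choosing a Frobenius element in each component, restricting to primes $\ell$ adapted to its eigenvalues, and using the Borel--Cantelli lemma. In positive characteristic we write almost every $\sigma$, modulo geometric monodromy, as a profinite power of a Frobenius element.

Proposition \ref{prop:upper} gives an upper bound of order $1/\ell^2$ for the proportion of pairs with a common fixed vector, outside the virtually abelian part of the representation. It applies even when every single element has a fixed vector. The virtually abelian part is then treated using the multiplicative orders of Frobenius eigenvalues.

We use two points from the work of Patankar and Rajan \cite{PR}. One is that a component of a semisimple group cannot collapse, because it induces an automorphism with a fixed subgroup of positive dimension; see also \cite{AG} for cosets with constant characteristic polynomial. The other is the expression \eqref{eqn:norm} of a power map on a coset as a twisted norm.

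\section{Passage to finite linear groups}
Let $\rho_\ell:G_K\to GL_n(\F_\ell)$ be the semisimplification of $M[\ell]\simeq T_\ell/\ell T_\ell$, and let $\Gamma_\ell$ be its image. For a single $\sigma\in G_K$, we have $M_\ell^\sigma\neq0$ if and only if $\rho_\ell(\sigma)$ has the eigenvalue $1$.

\subsection{Frobenius elements}\label{sec:frob}
Let $s$ be a closed point of $S$, and let $k$ be a finite extension of its residue field. A {\em Frobenius element} attached to $(s,k)$ is an element of a decomposition group above $s$ which induces $x\mapsto x^{|k|}$. We use it only at primes $\ell$ different from the residue characteristic, and we always take the latter different from $\ell_0$. By \cite{De} and Poincar\'e duality, its eigenvalues are algebraic numbers which are units away from the residue characteristic, and all their conjugates have absolute value $|k|^{-w/2}$.

If $p=0$, the Chebotarev density theorem says that every non-empty open subset of $G_K$ contains Frobenius elements with infinitely many residue characteristics. If $p>0$, let $\deg:G_K\to\hat\Z$ be the surjection given by the action on $\bar\F_p$. The theorem then takes the following form. If $\Lambda'$ is an open normal subgroup, the coset $\sigma\Lambda'$ contains a Frobenius element of degree $d$ for every sufficiently large integer $d\equiv\deg\sigma \pmod{[G_K:\Lambda']}$.

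It follows that a polynomial identity over $\Z$ in the coefficients of the characteristic polynomial, valid on $V_{\ell_0}$ throughout an open coset of $G_K$, is valid on that coset for every $T_\ell$ and every $\rho_\ell$. One such condition is that $g$ have at most $r$ distinct eigenvalues. Indeed, in characteristic zero or greater than $n$, this says that
\begin{equation}\label{eqn:hankel}
{\rm rank}\,\big({\rm Tr}(g^{a+b})\big)_{0\leq a,b<n}\leq r.
\end{equation}

Finally, a proper closed subvariety of a component of $\mathcal G$ has inverse image of measure zero in $G_K$ (see \cite{Se}). For the image of $G_K$ is an $\ell_0$-adic analytic group, and an analytic function with a zero set of positive measure vanishes on a non-empty open set, whose Zariski closure contains a component.

\subsection{Algebraic envelopes}\label{sec:nori}
In statements about subgroups of $GL_n(\F_\ell)$, the words ``bounded'' and ``large'' refer to constants depending only on $n$.

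Let $\ell$ be large and let $\Gamma\subset GL_n(\F_\ell)$ be completely reducible. Let $\Gamma^+$ be the subgroup generated by the elements $u$ of order $\ell$, and let $\bG$ be the algebraic group generated by the one-parameter groups $u^t=\exp(t\log u)$. The group $\Gamma$ normalizes $\bG$. Since $\bG$ and $\Gamma^+$ have the same invariant subspaces, $\bG$ is completely reducible, and hence semisimple. By a theorem of Nori \cite{No}, $\Gamma^+$ is the subgroup of $\bG(\F_\ell)$ generated by all its elements of order $\ell$. This is the image of the $\F_\ell$-points of the simply connected cover. Hence $\Gamma^+$ is perfect and has bounded index in $\bG(\F_\ell)$.

We also use Jordan's theorem: a subgroup of $GL_n(\F_\ell)$ of order prime to $\ell$ has a normal abelian subgroup of index at most $J=J(n)$. This abelian subgroup is diagonalizable over $\bar\F_\ell$, and so is generated by $n$ elements.

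\begin{lemma}\label{lem:structure}
There is a normal abelian subgroup $A$ of $\Gamma$, of order prime to $\ell$ and centralizing $\bG$, such that $\Gamma^0=\Gamma^+A$ has bounded index in $\Gamma$.
\end{lemma}
\begin{proof}
Let $Z$ be the centralizer of $\bG$ in $\Gamma$. It has no element of order $\ell$, since such an element would be central in $\bG$. The quotient $\Gamma/Z$ embeds in ${\rm Aut}(\bG)(\F_\ell)$, where the image of $\Gamma^+$ has bounded index. Take $A$ to be generated by the $J!$-th powers in $Z$.
\end{proof}

The next lemma follows from the non-vanishing of Vandermonde determinants.

\begin{lemma}\label{lem:vdm}
Let $F$ be a linear combination of at most $c$ functions $k\mapsto\gamma^k$, with $\gamma\in\bar\F_\ell^*$. If $F(0)\neq0$, then $F(k)\neq0$ for some $k$ with $1\leq k\leq c$.
\end{lemma}

\subsection{Independence}
We recall the following result, due to Serre and to Gajda and Petersen \cite{Se2,GP} when $p=0$, and to B\"ockle, Gajda and Petersen \cite{BGP} and Cadoret and Tamagawa \cite{CT} when $p>0$.

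\begin{theorem}\label{thm:indep}
There is an open normal subgroup $\Lambda$ of $G_K$ with the following properties. Put $\Pi=\Lambda$ if $p=0$, and $\Pi=\Lambda\cap\ker(\deg)$ if $p>0$. Put $N_\ell=\rho_\ell(\Pi)$. Then for some $\ell_1$ the map $\Pi\to\prod_{\ell\geq\ell_1}N_\ell$ is surjective. If $p>0$, then $N_\ell$ is generated by elements of order $\ell$ for $\ell\geq\ell_1$.
\end{theorem}

The references treat the full cohomology groups of separated schemes of finite type, and the conclusions pass to quotients of the Galois images. A Tate twist has no effect on $\ker(\deg)$. When $p=0$ it is accounted for by adding to $X$ the product of ${\mathbb G}_m$ with $i-1$ split nodal cubics, whose $H^i$ contains $\Q_\ell(-1)$; for $i=0$ only the cyclotomic character is involved.

An open subgroup of a product contains all but finitely many of the factors. So the theorem remains true if we shrink $\Lambda$ and increase $\ell_1$. We fix $\Lambda$ so small that it maps into the identity component of $\mathcal G$ and acts trivially on $T_{\ell_0}/\ell_0^2T_{\ell_0}$. In particular, no root of unity other than $1$ is an eigenvalue of an element of $\Lambda$ on $V_{\ell_0}$.

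For large $\ell$, the perfect group $\Gamma_\ell^+$ lies in $\rho_\ell(\Lambda)$, and $\Lambda/\Pi$ is abelian. Hence
\begin{equation}\label{eqn:plus}
\Gamma_\ell^+\subset N_\ell,\qquad\text{with equality if } p>0 .
\end{equation}

\section{Two estimates for finite linear groups}
\subsection{The eigenvalue $1$ on a coset}
\begin{proposition}\label{prop:lower}
There are an integer $R\geq 1$ and a constant $\kappa>0$, depending only on $n$, such that the following holds for large $\ell$. Let $\Gamma\subset GL_n(\F_\ell)$ be completely reducible, and let $N$ be a normal subgroup containing $\Gamma^+$. Let $\phi\in\Gamma$ be diagonalizable over $\F_\ell$, and suppose that no element of $\phi N$ has more distinct eigenvalues than $\phi$. Let $m\equiv1\pmod R$. Assume one of the following:
\begin{enumerate}
\item $\phi^mc^R$ has the eigenvalue $1$ for some $c\in N$ commuting with $\phi$;
\item $\Gamma^+\neq1$, and the eigenvalues of $\phi$ are $R^2$-th powers in $\F_\ell^*$.
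\end{enumerate}
Then at least $\kappa|N|/\ell$ elements of $\phi^mN$ have the eigenvalue $1$.
\end{proposition}

\begin{proof}
We take $R$ to be the factorial of a sufficiently large bounded integer.

{\em Step 1: a rational Borel subgroup normalized by $\phi$.}
Let $r$ be the number of distinct eigenvalues of $\phi$, and let $f$ be one of the minors expressing \eqref{eqn:hankel}. For $u_1,\dots,u_k\in\Gamma$ of order $\ell$, the polynomial $f(\phi u_1^{t_1}\cdots u_k^{t_k})$ vanishes on $\F_\ell^k$ and has degree less than $\ell$ in each variable. So it is zero. Thus every element of $\phi\bG(\bar\F_\ell)$ has at most $r$ distinct eigenvalues.

By Steinberg's theorem \cite[7.5]{St}, the semisimple element $\phi$ normalizes a Borel subgroup $\bB$ of $\bG$ and a maximal torus $\bT\subset\bB$, both over $\bar\F_\ell$. It therefore commutes with the cocharacter $\mu$ which is the sum of the positive coroots. Now $\mu$ acts by scalars on each eigenspace of $\phi$, for otherwise a general element $\phi\mu(y)$ would have more than $r$ distinct eigenvalues. These eigenspaces are defined over $\F_\ell$. Hence $\mu$ is defined over $\F_\ell$, and it commutes with every matrix commuting with $\phi$. As $\mu$ is regular, it determines $\bB$ and $\bT$, and these too are defined over $\F_\ell$.

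Let $H$ be the centralizer of $\mu$ in $\Gamma$. Its order is prime to $\ell$, since an element of order $\ell$ would lie in $\bT$. Let $U\subset\Gamma^+$ be the group of $\F_\ell$-points of the unipotent radical of $\bB$. The maximal tori of $\bB$ over $\F_\ell$ are conjugate under $U$, so the normalizer of $\bB$ in $N$ is $N_{\bB}=(H\cap N)U$.

{\em Step 2: condition {\rm (2)} implies condition {\rm (1)}.}
Let $\lambda\neq0$ be the highest weight of an irreducible $\bG$-submodule of $\bar\F_\ell^n$. Write $\lambda=\sum\ell^a\lambda_a$ with restricted dominant weights $\lambda_a$. By Steinberg's tensor product theorem at most $n$ of the $\lambda_a$ are non-zero, and their values on simple coroots are less than $n$. So $d=\sum\langle\lambda_a,\mu\rangle$ is positive and bounded, and it divides $R$.

The $\mu$-weight space of weight $\langle\lambda,\mu\rangle$ is stable under $\phi$, and for $y\in\F_\ell^*$ the element $\mu(y)$ acts on it by $y^d$. Let $z^{R^2}$, with $z\in\F_\ell^*$, be an eigenvalue of $\phi$ on this space. Put $c=\mu(z^{-mR/d})$. Then $c\in\Gamma^+$, because $\mu$ lifts to the simply connected cover, and $\phi^mc^R$ has the eigenvalue $1$.

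{\em Step 3: counting in $H$.}
Assume (1), and put $g=\phi^mc^R$. Both $\phi$ and $c$ lie in $H$. Let $A_0$ be a normal abelian subgroup of $H$ of index at most $J$, and let $A_1=A_0\cap N$. Since $g\in\phi A_0$, the elements $g$ and $\phi$ induce the same automorphism $\theta$ of $A_1$, of order at most $J$.

Let $A_1^\theta$ and $A'$ be the kernel and the image of the endomorphism $b\mapsto g^{-1}bgb^{-1}$ of $A_1$. Their intersection is killed by the order of $\theta$, and so is bounded. Hence $A_1^\theta A'$ has bounded index in $H\cap N$.

The elements $\phi$, $g$ and the group $A_1^\theta$ commute with one another. Choose a common eigenvector $v$ with $gv=v$, and let $\chi$ be the character by which $A_1^\theta$ acts on it. We claim that $\chi$ has order $O(\ell)$. Let $a\in A_1^\theta$, and let $(\alpha_s,\gamma_s)$, $1\leq s\leq n$, be the joint eigenvalues of $(\phi,a)$. By Lemma \ref{lem:vdm},
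\[
\prod_{\alpha_s\neq\alpha_t}(\alpha_s\gamma_s^k-\alpha_t\gamma_t^k)\neq0
\]
for some bounded $k\geq1$. So $\phi a^k$ has disjoint sets of eigenvalues on the $r$ eigenspaces of $\phi$. As it lies in $\phi N$, it is scalar on each of them. Thus $\chi(a)^k\in\F_\ell^*$, and the claim follows.

Consequently $A''=(\ker\chi)A'$ has index $O(\ell)$ in $H\cap N$. Every element of $gA''$ is conjugate under $A_1$ to an element of $g\ker\chi$, and so has the eigenvalue $1$.

{\em Step 4: counting in $gN$.}
The group $U$ acts trivially on the graded pieces of the filtration defined by $\mu$. So all elements of $Y=gA''U$ have the eigenvalue $1$, and $|Y|\gg|N_{\bB}|/\ell$.

Let $\mathcal B\simeq N/N_{\bB}$ be the set of Borel subgroups of $\bG$ over $\F_\ell$, and let $\nu(h)$ be the number of fixed points of $h\in\Gamma$ on $\mathcal B$. By the Bruhat decomposition, the number $b$ of orbits of $U$ on $\mathcal B$ is bounded. For any $h\in\Gamma$,
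\[
\sum_{u\in U}\nu(hu)\leq\sum_{\bB'\in\mathcal B}|{\rm Stab}_U(\bB')|=b\,|U|.
\]
Hence $\sum_{h\in Y}\nu(h)\leq b|Y|$. By the Cauchy--Schwarz inequality, $\sum_{h\in Y}1/\nu(h)\geq|Y|/b$.

Now count, with weight $1/\nu(h)$, the pairs $(h,\bB')$ in which $h\in gN$ has the eigenvalue $1$ and fixes $\bB'$. Each $h$ contributes at most $1$. Since conjugation by $N$ preserves $gN$, each $\bB'$ contributes at least $|Y|/b$. So the number of such $h$ is at least $|\mathcal B|\,|Y|/b\gg|N|/\ell$.
\end{proof}

\subsection{Common fixed vectors}
We first prove the algebraic analogue of the second estimate.

\begin{lemma}\label{lem:codim}
Over an algebraically closed field of characteristic zero, let $\bG\subset GL(W)$ be a connected semisimple group with $W^{\bG}=0$. Let $g_1,g_2\in GL(W)$ normalize $\bG$. Then the closed set $Y$ of pairs in $g_1\bG\times g_2\bG$ with a common non-zero fixed vector has codimension at least two.
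\end{lemma}

\begin{proof}
We use induction on $\dim\bG$; if $\bG$ is trivial then $Y$ is empty. Let $\tilde\bG$ be the Zariski closure of the group generated by $\bG$, $g_1$ and $g_2$. Replacing $W$ by its semisimplification for $\tilde\bG$ can only enlarge $Y$. So we may assume that $\tilde\bG$ is reductive.

Suppose that $Y_0$ is an irreducible component of $Y$ of codimension at most one. Let $\mathcal P$ be the closed set of pairs which normalize a common proper parabolic subgroup of $\bG$.

Suppose first that $Y_0\not\subset\mathcal P$. Choose a smooth point $(a,b)$ of $Y_0$, outside $\mathcal P$, at which the dimension of the common fixed space is minimal on $Y_0$. Let $\mathbf H$ be the Zariski closure of $\langle a,b\rangle$. It maps onto the reductive group $\tilde\bG/\bG$, so its unipotent radical lies in $\bG$. Since $(a,b)\notin\mathcal P$, the Borel--Tits theorem shows that this radical is trivial. Thus $\mathbf H$ is reductive.

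Let $v\neq0$ be fixed by $a$ and $b$, and let $\mathfrak g$ be the Lie algebra of $\bG$. Near $(a,b)$ the common fixed spaces form a vector bundle on $Y_0$. So for every tangent vector $((1+\epsilon\xi)a,(1+\epsilon\eta)b)$ to $Y_0$, there is $v'\in W$ with
\[
\xi v=(1-a)v',\qquad \eta v=(1-b)v'.
\]
Applying an $\mathbf H$-equivariant projection onto $\mathfrak gv$, we may take $v'\in\mathfrak gv$. Hence the image of the tangent space under the surjection $\mathfrak g\oplus\mathfrak g\to\mathfrak gv\oplus\mathfrak gv$ has dimension at most $\dim\mathfrak gv$. The codimension of $Y_0$ is therefore at least $\dim\mathfrak gv$. But $v$ is not fixed by $\bG$, and a semisimple group cannot act transitively on a quasi-affine curve. So $\dim\mathfrak gv\geq2$, a contradiction.

Suppose next that $Y_0\subset\mathcal P$. For a parabolic subgroup $\mathbf P$, the set of pairs normalizing a common conjugate of $\mathbf P$ is either empty, or irreducible of codimension at least $\dim\bG/\mathbf P$. So $Y_0$ is one of these sets, with $\dim\bG/\mathbf P=1$. Then $\bG=\bG_1\bG_2$ is an almost direct product, with $\bG_1$ of type $A_1$, and $\mathbf P=\bB_1\bG_2$ for a Borel subgroup $\bB_1$ of $\bG_1$. Both factors are normalized by $g_1$ and $g_2$. As $\bG_1$ has no outer automorphisms, we may assume that $g_1$ and $g_2$ centralize it.

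Take any $(a,b)\in g_1\bG_2\times g_2\bG_2$. Let $u\neq1$ be a unipotent element of $\bB_1$. Choose $t$ in a maximal torus of $\bB_1$ such that $at$ does not have the eigenvalue $1$ on any weight space of non-zero weight. The pair $(at,bu)$ lies in $Y_0$, so it fixes some $v\neq0$. Then $v$ has weight zero and $av=v$. Comparing weight components in $buv=v$ gives $bv=v$ and $uv=v$. Hence $v\in W^{\bG_1}$.

Thus every pair in $g_1\bG_2\times g_2\bG_2$ has a common non-zero fixed vector in $W^{\bG_1}$. As $\bG_2$ has no invariants on this space, the induction hypothesis is contradicted.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $\Gamma\subset GL_n(\F_\ell)$ be completely reducible, and suppose that $\Gamma^+$ fixes no non-zero vector. Then the proportion of pairs in $\Gamma\times\Gamma$ with a common non-zero fixed vector is $O(\ell^{-2})$, with a constant depending only on $n$.
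\end{proposition}

\begin{proof}
We may assume that $\ell$ is large. The envelope $\bG$ is a product of at most $2n^2$ one-parameter groups $u^t$. Consider the following statement: if a product of $2n^2$ such one-parameter subgroups of $GL_n$ is a completely reducible group without invariants, normalized by $g_1$ and $g_2$, then the corresponding set $Y$ has codimension at least two. This is a first-order sentence about algebraically closed fields. By Lemma \ref{lem:codim} it holds in characteristic zero, and hence in every large characteristic.

The sets $Y$ belong to a constructible family depending only on $n$. So for $g_1,g_2\in\Gamma$ we have $|Y(\F_\ell)|\ll\ell^{2\dim\bG-2}$. Since $|\Gamma^+|\gg\ell^{\dim\bG}$, the bound holds on every set $g_1\Gamma^+\times g_2\Gamma^+$.
\end{proof}

\section{Proof of Theorem \ref{thm:one}}
From now on, constants may depend on the system.

\subsection{Degenerate components}
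In Part (2), Section \ref{sec:frob} shows that $P\in\Q[t]$, and that every $\sigma\in\Omega$ has characteristic polynomial $P$ on every $T_\ell$. The assertion follows.

For Part (3), note that $\Omega$ contains Frobenius elements attached to finite fields of different sizes. If $w\neq0$, their characteristic polynomials differ. Suppose instead that the identity component of $\mathcal G$ is not solvable. After semisimplifying $V_{\ell_0}$, it is reductive with non-trivial derived group. Every component contains a semisimple element $g$. As in Step 1 above, $g$ commutes with a sum $\mu$ of positive coroots, and the characteristic polynomial of $g\mu(y)$ varies with $y$.

It remains to prove Part (1). Assume that the component is not degenerate. Call $\sigma\in\Omega$ {\em regular} if its number of distinct eigenvalues on $V_{\ell_0}$ is the maximum for the component, and its characteristic polynomial is not a product of cyclotomic polynomials. The regular elements form an open set of full measure in $\Omega$.

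Let $\phi$ be a regular Frobenius element. It has an eigenvalue $\alpha$ which is not a root of unity. Let $\phi_\ell$ be the semisimple part of $\rho_\ell(\phi)$. For large $\ell$, we have $\phi_\ell N_\ell=\rho_\ell(\phi)N_\ell$ by \eqref{eqn:plus}, and the distinct eigenvalues of $\phi$ remain distinct modulo $\ell$. By Section \ref{sec:frob}, no element of $\phi_\ell N_\ell$ has more distinct eigenvalues than $\phi_\ell$. If $\ell$ splits completely in the field $L$ generated by the eigenvalues of $\phi$, then $\phi_\ell$ is diagonalizable over $\F_\ell$.

\subsection{Characteristic zero}
Every coset of $\Lambda$ in $\Omega$ contains a regular Frobenius element $\phi$. Put $h=[G_K:\Lambda]$. Since $\alpha$ is not a root of unity, the primes $\lambda$ of $L$ at which $\alpha$ has order prime to $Rh$ contain a set of positive Dirichlet density \cite{Pe}. Keeping only those of degree one, we get a set $\mathcal L$ of rational primes, split in $L$, with $\sum_{\ell\in\mathcal L}1/\ell=\infty$.

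For large $\ell\in\mathcal L$, choose $b$ with $\alpha^{1+Rhb}\equiv1\pmod\lambda$. Condition (1) of Proposition \ref{prop:lower} holds with $m=1$ and $c=\phi_\ell^{hb}$. So for $\sigma\in\phi\Lambda$, the event $M_\ell^\sigma\neq0$ has probability at least $\kappa/\ell$. These events are independent by Theorem \ref{thm:indep}. By the second Borel--Cantelli lemma, almost surely infinitely many of them occur.

\subsection{Positive characteristic}
Here $\Pi$ has infinite index, and most of its cosets contain no Frobenius element. The following lemma is a substitute.

\begin{lemma}\label{lem:power}
For almost all $\sigma\in\Omega$, there are a regular Frobenius element $\phi\in\Omega$ and an element $m\in1+R\hat\Z$, divisible by infinitely many primes, such that $\sigma\in\phi^m\Pi$.
\end{lemma}

\begin{proof}
Put $\delta=\deg\sigma$. Almost surely $\sigma$ is regular, and $\delta$ has non-zero image in every $\Z_r$. By Dirichlet's theorem and the second Borel--Cantelli lemma, we may also assume that every invertible residue class, to every modulus, contains infinitely many primes dividing $\delta$.

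Choose an open normal subgroup $\Lambda'$ of $G_K$, contained in $\Lambda$, such that $\sigma\Lambda'$ consists of regular elements. Put $k=R\,[G_K:\Lambda']$. Write $\delta=d_0\delta'$, where $d_0$ is a positive integer and $\delta'\in\hat\Z$ is invertible modulo $k$. Take a large prime $r$ dividing $\delta'$, with $r\equiv\delta'\pmod k$.

Since $d_0r\equiv\delta\pmod k$, there is a Frobenius element $\phi\in\sigma\Lambda'$ of degree $d_0r$. Put $m=\delta'/r$. Then $m\equiv1\pmod k$, so $\phi^m\in\sigma\Lambda'$. Also $\deg\phi^m=\delta$. Hence $\sigma\in\phi^m\Pi$.
\end{proof}

Let $\sigma$, $\phi$ and $m$ be as in the lemma. There are two cases.

{\em Suppose that $N_\ell\neq1$ for all large $\ell$.} Let $\ell$ be a large prime which splits completely in the field generated by the $R^2$-th roots of the eigenvalues of $\phi$. By \eqref{eqn:plus}, condition (2) of Proposition \ref{prop:lower} holds, with $m$ replaced by an integer congruent to it modulo $R|\Gamma_\ell|$. So for $\pi\in\Pi$, the event $M_\ell^{\sigma\pi}\neq0$ has probability at least $\kappa/\ell$. By independence, infinitely many of these events occur for almost all $\pi$. Fubini's theorem completes the proof in this case.

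{\em Suppose that $N_\ell=1$ for infinitely many $\ell$.} Two Frobenius elements in the same coset of $\Pi$ then have the same characteristic polynomial, since these polynomials agree modulo infinitely many primes.

Let $\ell$ now be arbitrary, and let $\tau\in G_K$ and $\pi\in\Pi$. Modulo $\Lambda\cap\ker\rho_\ell$, the elements $\tau$ and $\tau\pi$ are represented by Frobenius elements of the same degree. These lie in the same coset of $\Pi$. So $\rho_\ell(\tau)$ and $\rho_\ell(\tau\pi)$ have the same characteristic polynomial. In particular this holds for $\rho_\ell(\sigma)$ and $\rho_\ell(\phi)^m$.

By Schinzel's theorem on primitive divisors \cite{Sc}, for every large integer $r$ there is a prime of $L$ at which $\alpha$ is a unit of multiplicative order exactly $r$. Let $r$ run over the primes dividing $m$. We obtain infinitely many $\ell$ for which $\rho_\ell(\phi)^m$, and hence $\rho_\ell(\sigma)$, has the eigenvalue $1$. This proves Theorem \ref{thm:one}.

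\section{Proof of Theorem \ref{thm:several}}
Let $W$ be a composition factor of $M[\ell]$. The normal subgroup $\Gamma_\ell^+$ either acts trivially on $W$ or has no invariants in $W$. In the second case, Proposition \ref{prop:upper} shows that $W^\sigma\neq0$ with probability $O(\ell^{-2})$. By the first Borel--Cantelli lemma, we may disregard these factors.

So assume that $\Gamma_\ell^+$ acts trivially on $W$. Let $\Gamma_\ell^0=\Gamma_\ell^+A_\ell$ be as in Lemma \ref{lem:structure}. Then $W\otimes\bar\F_\ell$ is a sum of characters $\chi$ of $\Gamma_\ell^0$, all of the same order. If $W^\sigma\neq0$, then by projecting a fixed vector to an eigenspace we find one of these characters such that
\begin{equation}\label{eqn:trivial}
\chi\ \text{ is trivial on }\ \langle\rho_\ell(\sigma_1),\dots,\rho_\ell(\sigma_e)\rangle\cap\Gamma_\ell^0 .
\end{equation}
Fix an integer $D\geq1$ divisible by $[G_K:\Lambda]$ and by all the indices $[\Gamma_\ell:\Gamma_\ell^0]$. We write $\chi(\tau^D)$ for $\chi(\rho_\ell(\tau)^D)$.

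\subsection{Characters of bounded order}
Let $m_0$ be the least multiplicity of the eigenvalue $1$ on $V_{\ell_0}$ among the elements of $\Lambda$. It is attained on an open set. Fix a Frobenius element $\phi\in\Lambda$ which attains it.

\begin{lemma}\label{lem:small}
For large $\ell$, if $\chi(\phi^D)=1$, then the image of $G_K$ on $W$ has bounded order.
\end{lemma}

\begin{proof}
The eigenvalues of $\phi$ other than $1$ are not roots of unity. So for large $\ell$, the element $g=\rho_\ell(\phi^D)$ has the eigenvalue $1$ with multiplicity exactly $m_0$. By Section \ref{sec:frob}, every element of $\rho_\ell(\Lambda)$ has it with multiplicity at least $m_0$.

Let $a\in A_\ell\cap\rho_\ell(\Lambda)$. It commutes with $g$; let $(\beta_s,\gamma_s)$ be the joint eigenvalues of $(g,a)$. By Lemma \ref{lem:vdm}, we have $\prod_{\beta_s\neq1}(\beta_s\gamma_s^k-1)\neq0$ for some $k$ with $1\leq k\leq2^n$. Applying the multiplicity bound to $ga^k$, we see that $\gamma_s^k=1$ whenever $\beta_s=1$. In particular $\chi(a)^k=1$. Hence $\chi$ has bounded order, and the lemma follows.
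\end{proof}

We take $C$ larger than this bound, for each of the Frobenius elements fixed below, and consider only those $W$ whose image has order greater than $C$. For these, $\chi(\phi^D)$ is the reduction of an eigenvalue of $\phi^D$ which is not a root of unity.

\subsection{Positive characteristic}
Since $\sum r^{-2}$ converges, $\deg\sigma_1$ and $\deg\sigma_2$ almost surely generate an open subgroup of $\hat\Z$ topologically. The closed subgroup generated by $\sigma_1^D$, $\sigma_2^D$ and $\Pi$ is then open in $\Lambda$. So it contains $\phi^{Db}$, for some $b\geq1$ independent of $\ell$.

By \eqref{eqn:plus}, condition \eqref{eqn:trivial} forces $\chi(\phi^D)^b=1$. This can happen for only finitely many $\ell$.

\subsection{Characteristic zero}
Fix two Frobenius elements $\phi_1,\phi_2$ as above, with different residue characteristics. For $a=1,2$, let $\mathcal S_a$ be the finite set of those products of at most $D$ eigenvalues of $\phi_a^D$, repetitions allowed, which are not roots of unity. The conjugates of an element of $\mathcal S_a$ all have the same absolute value, so by Kronecker's theorem it is not a unit. But it is a unit away from the residue characteristic of $\phi_a$. Hence any $b_1\in\mathcal S_1$ and $b_2\in\mathcal S_2$ are multiplicatively independent.

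For large $\ell$, let $o_\ell$ be the least order of a group generated by the reductions of such a pair at a prime above $\ell$. Then
\begin{equation}\label{eqn:sum}
\sum_\ell o_\ell^{-2}<\infty .
\end{equation}
This follows from a standard counting argument (compare \cite{GM}). If $o_\ell\leq y$, then by the pigeonhole principle a prime above $\ell$ divides a non-zero number $b_1^ub_2^v-1$ with $|u|,|v|\leq\sqrt y$. There are $O(y)$ such numbers, each with $O(\sqrt y)$ prime divisors. So $o_\ell\leq y$ for only $O(y^{3/2})$ primes $\ell$, which gives \eqref{eqn:sum}.

It now suffices to show that \eqref{eqn:trivial} has probability $O(o_\ell^{-2})$ for each $\chi$.

{\em Suppose that $w\neq0$.} For $g\in\Gamma_\ell$ and $h\in\Gamma_\ell^0$ we have
\begin{equation}\label{eqn:norm}
\chi((gh)^D)=\chi(g^D)\psi(h),\qquad \psi(h)=\prod_{k=0}^{D-1}\chi(g^{-k}hg^k).
\end{equation}
The value $\psi(\phi_a^D)$ is the reduction of a product of $D$ eigenvalues of $\phi_a^D$. As $w\neq0$, this product has absolute value different from $1$, and so lies in $\mathcal S_a$. Thus the character $\psi$ has order at least $o_\ell$. By \eqref{eqn:norm}, each of the independent events $\chi(\sigma_1^D)=1$ and $\chi(\sigma_2^D)=1$ has probability at most $1/o_\ell$.

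{\em Suppose that $w=0$ and $e\geq3$.} Now $\psi$ may be trivial, but $\chi$ still has order at least $o_\ell$. Fix the cosets $\rho_\ell(\sigma_a)\Gamma_\ell^0$. Let $\Gamma'$ be the group they generate, and put
\[
Q=\Gamma'/\Gamma_\ell^0,\qquad
\Delta=\bigcap_{g\in\Gamma'}g(\ker\chi)g^{-1},\qquad
\bar A=\Gamma_\ell^0/\Delta .
\]
The group $\bar A$ is abelian, is generated by $n$ elements, and has order at least $o_\ell$.

If \eqref{eqn:trivial} holds, it holds for all the $\Gamma'$-conjugates of $\chi$. The images of the $\sigma_a$ then generate a complement to $\bar A$ in $\Gamma'/\Delta$, and they are determined by this complement. The number of complements is at most $|\bar A|\,|H^1(Q,\bar A)|$. The last factor is bounded, since that group has bounded rank and is killed by $|Q|$. So the probability of \eqref{eqn:trivial} is $O(|\bar A|^{1-e})=O(o_\ell^{-2})$.

This proves Theorem \ref{thm:several}.

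\section{Proof of Theorem \ref{thm:main} and of the corollaries}
\subsection{Proof of Theorem \ref{thm:main}}
Assertion (a) follows from Parts (1) and (3) of Theorem \ref{thm:one}.

Since $w\neq 0$, no Frobenius eigenvalue is a root of unity. So for large $\ell$, no composition factor of $M[\ell]$ has image of order at most $C$. If $M_\ell^\sigma\neq0$, then $W^\sigma\neq0$ for some composition factor $W$. Thus (b) follows from Theorem \ref{thm:several}.

Finally, $\det(1-g)$ is non-zero at Frobenius elements, so it vanishes identically on no component of $\mathcal G$. Hence almost surely $\sigma_1$ has no non-zero fixed vector in $V_{\ell_0}$, and $M_{\ell_0}^\sigma$ is finite. As $\ell_0$ was arbitrary, (c) follows.

\subsection{Proof of Corollary \ref{cor:chow}}
Let $T_\ell$ be $H^i(X_{\bar K},\Z_\ell(j))$ modulo torsion. Then $H^i(X_{\bar K},\Q_\ell/\Z_\ell(j))$ contains $M_\ell$, with quotient the torsion subgroup of $H^{i+1}(X_{\bar K},\Z_\ell(j))$. This quotient is finite, and it vanishes for large $\ell$ by Gabber's theorem \cite{Ga}. So the first assertion follows from Theorem \ref{thm:main}.

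The second follows from the first, because Bloch's map embeds $CH^2(X_{\bar K})[\ell^\infty]$ equivariantly in $H^3(X_{\bar K},\Q_\ell/\Z_\ell(2))$ \cite{CSS}.

\subsection{Proof of Corollary \ref{cor:k3}}
We use the system given by the Tate modules of the divisible group $\Br(X_{\bar K})$. Let $\mathbf H$ be the Hodge group of the transcendental lattice. It is connected and reductive, and has no invariants on this lattice. By a theorem of Cadoret and Moonen \cite{CM}, after a finite extension of $K$ the image of Galois is a subgroup of $\mathbf H(\Z_\ell)$ of index bounded independently of $\ell$. So for large $\ell$, no composition factor of $\Br(X_{\bar K})[\ell]$ has image of order at most $C$. The case $e\geq3$ follows from Theorem \ref{thm:several}.

For $e=1$, by Theorem \ref{thm:one} it suffices to show that an element $g$ of a degenerate component has the eigenvalue $1$. Such a component exists only if $\mathbf H$ is a torus. By Zarhin's description of Hodge groups \cite{Za}, it is then a maximal torus of the even orthogonal group, with weights $\pm e_1,\dots,\pm e_{n/2}$. The element $g$ permutes the weight lines. Consider one of its cycles.

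If the cycle contains no pair of opposite weights, the sum of its weights is non-zero. The characteristic polynomial of $gt$ then varies with $t\in\mathbf H$, contrary to degeneracy. So the cycle has length $2k$, and $g^k$ interchanges two opposite lines. An isometry of a hyperbolic plane which interchanges its isotropic lines is an involution. Hence $g^{2k}$ is trivial on the lines of the cycle, and $g$ has the eigenvalue $1$.

\end{document}
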